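\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Logarithmic criticality breaking for the Schr\"odinger equation]{Logarithmic criticality breaking for the defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent{\bf Abstract} We prove global regularity and scattering for the energy supercritical equation $i\partial_tu+\Delta u=|u|^4u\log(2+|u|^2)$ in three dimensions, for large data with no symmetry. This is the Schr\"odinger counterpart of a wave equation treated by Tao for radial data. Earlier results for the Schr\"odinger equation required radial data and allowed only a small power of a double logarithm. Following a scheme that Barker and Prange used for the Navier-Stokes equations, we deduce the result from a quantitative estimate at the critical level. That estimate bounds the amplitude of the solution by a single exponential of a subquadratic power of the energy.
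\vspace{0.3cm}

\section{Introduction}

We study the large data Cauchy problem for the defocusing Schr\"odinger equation
\begin{equation}\label{e.nls}
i\partial_tu+\Delta u=g(|u|^2)|u|^4u,\qquad u(0,\cdot)=u_0,\qquad\textrm{in}\ \R\times\R^3,
\end{equation}
where $g(\rho)=\log^\alpha(2+\rho)$ and $\alpha\geq0$. The data belong to $\HH:=\dot H^1(\R^3)\cap\dot H^2(\R^3)$, which embeds in $L^6\cap L^\infty$. Solutions conserve the energy
\begin{equation*}
\mathcal E(u):=\int\limits_{\R^3}\Big(|\nabla u|^2+\int_0^{|u|^2}s^2g(s)\,ds\Big)dx.
\end{equation*}
For $\alpha=0$, both the equation and the energy are left unchanged by the rescaling
\begin{equation}\label{e.scaling}
u_\lambda(t,x)=\lambda^{\frac12}u(\lambda^2t,\lambda x).
\end{equation}
In this \emph{critical} case, global regularity and scattering are due to Bourgain \cite{Bou99} for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08} in general; see also \cite{KV12}. For $\alpha>0$, the function $u_\lambda$ solves \eqref{e.nls} with $g(\cdot/\lambda)$ in place of $g$. The nonlinearity thus gains a factor of order $|\log\lambda|^\alpha$ at small scales $\lambda$, and the energy is \emph{logarithmically supercritical}.

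Tao \cite{Tao07} proved global regularity for the wave equation with the same nonlinearity, $\alpha=1$ and radial data. He suggested that versions of this result should hold without symmetry and for other slightly supercritical equations. Our purpose is to prove such a result for \eqref{e.nls}, with $\alpha=1$ and no symmetry assumption.

We begin with the critical estimate behind it. Let $\Lambda\geq1$ and $a>0$. We call $F$ \emph{$(\Lambda,a)$-quintic} if $F(z)=V'(|z|^2)z$ for a smooth real function $V$ on $[0,\infty)$ with $V(0)=0$, and
\begin{align}
|F(z)|+|z||DF(z)|&\leq\Lambda|z|^5&&\mbox{for all } z\in\mathbb C,\label{e.F1}\\
\rho V'(\rho)-V(\rho)&\geq\Lambda^{-1}\rho^3&&\mbox{for all }\rho\geq a^2.\label{e.F2}
\end{align}
For instance, $|z|^4z$ is $(6,a)$-quintic for every $a$.

\begin{theorem}\label{theo.crit}
For every $\Lambda\geq1$ there exists $C(\Lambda)\in(0,\infty)$ with the following property. Let $F$ be $(\Lambda,a)$-quintic, let $E\geq2$, and let $u\in C([0,T];\HH)$ solve $i\partial_tu+\Delta u=F(u)$.\\
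Assume that
\begin{equation*}
\|\nabla u\|^2_{L^\infty(0,T;L^2(\R^3))}\leq E,
\end{equation*}
and that
\begin{equation}\label{e.hyplin}
\|e^{it\Delta}u(0)\|_{L^\infty(\R^3)}\leq a\qquad\mbox{for}\quad\max(0,T-a^{-4})\leq t\leq T.
\end{equation}
Then
\begin{equation}\label{e.crit}
\|u(T)\|_{L^\infty(\R^3)}\leq a\exp\big(C(\Lambda)E^{\frac{19}{10}}\log E\big).
\end{equation}
\end{theorem}

The way we use this estimate comes from the work of Barker and Prange \cite{BP21} on the Navier-Stokes equations, which builds on an idea of Bulut \cite{Bul20}. They bound a critical norm by a supercritical quantity times a very weak power of a subcritical norm. A quantitative critical estimate then returns a bound on the subcritical norm, and the argument closes. Related results for the wave equation can be found in \cite{Roy09,BD18,CH19}. In our setting the subcritical norm is $M=\|u\|_{L^\infty_{t,x}}$, and the critical quantity is $E\approx\mathcal E(u_0)(\log M)^{\alpha/2}$. To reach $\alpha=1$, we therefore need the exponent of $E$ in \eqref{e.crit} to be less than $2$.

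Our main result is the following consequence of Theorem \ref{theo.crit}.

\begin{theorem}\label{theo.log}
Let $0\leq\alpha<\frac{20}{19}$, for instance $\alpha=1$. For every $u_0\in\HH$, equation \eqref{e.nls} has a unique global solution $u\in C(\R;\HH)$, and
\begin{equation}\label{e.logbound}
\|u\|_{L^\infty(\R\times\R^3)}\leq C(1+\|u_0\|_{\HH})^2+\exp\big((2+\mathcal E(u_0))^{C}\big),
\end{equation}
with $C=C(\alpha)$. The solution scatters: there are $u_\pm\in\HH$ such that
\begin{equation*}
\|u(t)-e^{it\Delta}u_\pm\|_{\HH}\rightarrow0\qquad\mbox{as}\quad t\rightarrow\pm\infty.
\end{equation*}
If $u_0\in H^k(\R^3)$ for an integer $k\geq2$, then $u\in C(\R;H^k(\R^3))$.
\end{theorem}

The closest earlier result is due to Roy \cite{Roy11}. In dimensions three and four, he proved global regularity and scattering for radial data when the critical nonlinearity is multiplied by $(\log\log(10+|u|^2))^c$, with $c>0$ small. To our knowledge, no result for arbitrary large data was available with an unbounded $g$ in the absence of symmetry, nor with $g=\log^\alpha(2+\cdot)$, $\alpha>0$, for radial data.

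The double logarithm has a simple origin. For radial solutions of the critical equation, the known bound on the $L^{10}_{t,x}$ norm is exponential in a power of the energy \cite{Tao05}. Propagating a subcritical norm by slicing in time costs a second exponential. Without symmetry, the bound of \cite{CKSTT08} is much larger. Theorem \ref{theo.crit} avoids these losses because its proof never estimates the $L^{10}_{t,x}$ norm.

\noindent{\bf Outline of the proof of Theorem \ref{theo.crit}.} We describe the three mechanisms involved and where they come from.

\noindent{\underline{First: a gap at the final time.}} The energy of $u(T)$ cannot be significant at too many dyadic frequencies. Hence a long band of frequencies, not too far above $a^2$, carries little energy. We show that any such gap forces a pointwise bound on $u(T)$. Counting scales at the final time is also the source of the bounds in \cite{Tao05,Tao19}.

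\noindent{\underline{Second: trapping of the high frequency mass.}} We subtract from $u$ the free evolution of its low frequencies. The remainder $w$ has small mass, and can only gain mass at a rate governed by $\int|w|^5$. Morawetz estimates bound this integral in terms of the mass of $w$, so the mass stays small. Morawetz estimates for a part of the solution appear in \cite{CKSTT08,KV12} and, with a free wave subtracted, in \cite{DLM19}. We combine the interaction Morawetz estimate of \cite{CKSTT04} with an adaptation of Serre's compensated integrability \cite{Ser18}. The latter is what brings the exponent of $E$ below $2$.

\noindent{\underline{Third: transfer to smaller scales.}} By the dispersive estimate, used as in \cite{Tao05}, the same integral $\int|w|^5$ controls the waves emitted by the nonlinearity. These waves are so weak that we may restart with a higher frequency cutoff, and hence a smaller mass. After infinitely many restarts before time $T$, only a bounded free wave is left.

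\noindent{\bf Notation and local theory.} We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. The operator $P_{\leq N}$ has symbol $\varphi(\xi/N)$, where $\varphi$ is smooth, $0\leq\varphi\leq1$, $\varphi=1$ on $B(0,1)$ and $\varphi=0$ outside $B(0,2)$. We set $P_{>N}=1-P_{\leq N}$.

For all our nonlinearities, $u\mapsto F(u)$ is Lipschitz on bounded subsets of $\HH$. Moreover, $\|F(u)\|_X\leq C(\|u\|_\infty)\|u\|_X$ for $X=\HH$ and for $X=H^k$. It follows in the standard way that the Cauchy problem is locally well-posed in $\HH$, that $H^k$ regularity persists, and that a solution can be continued as long as it remains bounded.

\section{Quantitative control of the amplitude at the critical level}
\label{sec.crit}

We prove Theorem \ref{theo.crit} in four steps:
\begin{enumerate}[label=(Step \arabic*)]
\item Morawetz estimates in the presence of sources, see Proposition \ref{prop.mor};
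\item trapping of the high frequency mass, see Proposition \ref{prop.trap};
\item selection of a frequency gap and control of the waves coming from the past;
\item transfer of the smallness to arbitrarily small scales.
\end{enumerate}

In this section, implicit constants depend only on $\Lambda$. We may assume that $E$ is as large as we wish in terms of $\Lambda$. By approximating $u(0)$ in $\HH$, and doubling $a$ and $E$, we may also assume that $u\in C^\infty([0,T];H^\infty)$, where $H^\infty=\bigcap_kH^k(\R^3)$. The rescaling \eqref{e.scaling} preserves $\Lambda$ and $E$, and replaces $(a,T)$ by $(\lambda^{1/2}a,\lambda^{-2}T)$.

\noindent{\bf Step 1: Morawetz estimates in the presence of sources.} To a function $w$ we associate
\begin{equation*}
\rho:=|w|^2,\qquad j:=2\im(\bar w\nabla w),\qquad S_{kl}:=4\re(\partial_k\bar w\,\partial_lw).
\end{equation*}
Below, $D^2$ is the Hessian in $x$ and $D^2_{t,x}$ is the Hessian in $(t,x)$.

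\begin{proposition}\label{prop.mor}
Let $J$ be a compact interval and $w\in C^\infty(J;H^\infty)$.\\
Assume that
\begin{equation}\label{e.system}
\partial_t\rho+\nabla\cdot j=\sigma,\qquad\partial_tj+\nabla\cdot(S-D^2\rho)+\nabla\Pi=b
\end{equation}
in the sense of distributions, where $\sigma,b,\Pi\in L^1(J\times\R^3)$ and $\Pi\geq0$. Let $m,p>0$ satisfy
\begin{equation*}
\|\rho\|_{L^\infty_tL^1_x}+\|\sigma\|_{L^1_{t,x}}\leq m,\qquad\|j\|_{L^\infty_tL^1_x}+\|b\|_{L^1_{t,x}}\leq p.
\end{equation*}
Then
\begin{align}
\int\limits_J\int\limits_{\R^3}\rho^2\,dxdt&\lesssim mp,\label{e.mor1}\\
\int\limits_J\int\limits_{\R^3}\rho^\frac12\Pi^\frac34\,dxdt&\lesssim|J|^\frac14m^\frac12p^\frac34.\label{e.mor2}
\end{align}
\end{proposition}

Estimate \eqref{e.mor1} is the interaction Morawetz estimate of \cite{CKSTT04}, with sources. For \eqref{e.mor2} we follow Serre \cite{Ser18} and test \eqref{e.system} against the gradient of a solution to a Monge-Amp\`ere equation. His theorem requires a nonnegative tensor, and ours is not, because of the term $-D^2\rho$. We choose the right hand side of the Monge-Amp\`ere equation proportional to $\rho$, and the extra contribution then has the right sign. The computation behind this is of the type used by Kolesnikov \cite{Kol13} for the regularity of transport maps.

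We need the following theorem of Li \cite{Li90}. \emph{Let $f$ be smooth and positive on a flat torus, and let $A_0$ be a symmetric positive definite matrix whose determinant is the mean of $f$. Then there is a smooth function $\theta$ on the torus such that $A_0+\mathrm{Hess}\,\theta$ is positive definite and has determinant $f$.}

\begin{proof}[Proof of Proposition \ref{prop.mor}]
For $\xi\in\R^3$ we have
\begin{equation}\label{e.algebra}
(j\cdot\xi)^2+(\nabla\rho\cdot\xi)^2=|2\bar w\,\xi\cdot\nabla w|^2=\rho\,S\xi\cdot\xi.
\end{equation}

We start with \eqref{e.mor1}. Let $\psi(x)=(\delta^2+|x|^2)^{1/2}$, and set
\begin{equation*}
\mathcal I(t):=\iint\nabla\psi(x-y)\cdot j(t,x)\,\rho(t,y)\,dxdy.
\end{equation*}
Since $|\nabla\psi|\leq1$, we have $|\mathcal I|\leq mp$. By \eqref{e.system},
\begin{align*}
\mathcal I'=\ &\iint D^2\psi(x-y):\big(S(x)\rho(y)-j(x)\otimes j(y)\big)+\iint\Delta\psi(x-y)\Pi(x)\rho(y)\\
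&-\iint\Delta^2\psi(x-y)\rho(x)\rho(y)+\iint\nabla\psi(x-y)\cdot\big(b(x)\rho(y)+j(x)\sigma(y)\big).
\end{align*}
The function $\psi$ is convex and even. Hence the second integral is nonnegative. So is the first, by symmetrizing in $(x,y)$ and using \eqref{e.algebra}. The last one has $L^1(J)$ norm at most $2mp$. We integrate over $J$ and let $\delta\rightarrow0$. Since $-\Delta^2\psi$ is an approximate identity of mass $8\pi$, we obtain \eqref{e.mor1}.

We turn to \eqref{e.mor2}. Take $\chi$ smooth and compactly supported in the interior of $J$, with $0\leq\chi\leq1$ and $\int|\chi'|\leq2$. For $L$ large, multiply $\rho,j,S,\Pi$ by $\chi(t)$ and sum their translates over $L\Z^4$. Then add the constant $m|J|L^{-4}$ to the density. This gives functions $\tilde\rho,\tilde\jmath,\tilde S,\tilde\Pi$ on $\T_L=\R^4/L\Z^4$. They solve \eqref{e.system} with sources $\tilde\sigma,\tilde b$, the periodizations of $\chi\sigma+\chi'\rho$ and $\chi b+\chi'j$. We have
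\begin{equation*}
\|\tilde\sigma\|_{L^1(\T_L)}\leq2m,\qquad\|\tilde b\|_{L^1(\T_L)}\leq2p,\qquad\|\tilde\rho\|_{L^1(\T_L)}\leq2m|J|.
\end{equation*}
The density $\tilde\rho$ is positive. It is smooth, because all derivatives of $\chi\rho$ are integrable. Applying the Cauchy-Schwarz inequality to the sum of the translates of $2\chi\bar w\,\xi\cdot\nabla w$, we get, in the sense of quadratic forms,
\begin{equation*}
\tilde\rho\,\tilde S\geq\tilde\jmath\otimes\tilde\jmath+\nabla\tilde\rho\otimes\nabla\tilde\rho.
\end{equation*}
Therefore
\begin{equation}\label{e.tensor}
\mathcal T:=\begin{pmatrix}\tilde\rho&\tilde\jmath^{\,T}\\ \tilde\jmath&\tilde S-D^2\tilde\rho+\tilde\Pi I\end{pmatrix}\geq\mathcal T_1+\mathcal T_2,
\end{equation}
where
\begin{equation*}
\mathcal T_1:=\begin{pmatrix}\tilde\rho&\tilde\jmath^{\,T}\\ \tilde\jmath&\tilde\rho^{-1}\tilde\jmath\otimes\tilde\jmath+\tilde\Pi I\end{pmatrix},\qquad\mathcal T_2:=\begin{pmatrix}0&0\\0&-\tilde\rho D^2\log\tilde\rho\end{pmatrix}.
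\end{equation*}
The matrix $\mathcal T_1$ is nonnegative and has determinant $\tilde\rho\,\tilde\Pi^3$.

Let $A_0=L^{-1}\mathrm{diag}(m^{-1},p^{-1},p^{-1},p^{-1})$. Li's theorem gives $\theta\in C^\infty(\T_L)$ such that
\begin{equation*}
A:=A_0+D^2_{t,x}\theta>0,\qquad\det A=\kappa\tilde\rho,\qquad\kappa^{-1}=mp^3\int\limits_{\T_L}\tilde\rho\leq2|J|m^2p^3.
\end{equation*}
Greek indices run over $0,\dots,3$ and Latin indices over $1,2,3$. On each line in the direction $\nu$, the function $\partial_\nu\theta$ is $L$-periodic, has mean zero, and has derivative at least $-(A_0)_{\nu\nu}$. Hence $|\partial_t\theta|\leq m^{-1}$ and $|\partial_k\theta|\leq p^{-1}$. Integrating by parts,
\begin{equation}\label{e.upper}
\int\limits_{\T_L}A:\mathcal T=A_0:\int\limits_{\T_L}\mathcal T-\int\limits_{\T_L}\big(\tilde\sigma\,\partial_t\theta+\tilde b\cdot\nabla\theta\big)\leq6+o(1)\quad\mbox{as}\ L\rightarrow\infty,
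\end{equation}
since $\int_{\T_L}\mathcal T$ is bounded independently of $L$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{e.lower}
A:\mathcal T_1\geq4(\det A\det\mathcal T_1)^\frac14=4\kappa^\frac14\tilde\rho^\frac12\tilde\Pi^\frac34.
\end{equation}

It remains to find the sign of $\int A:\mathcal T_2$. Write $(A^{\mu\nu})=A^{-1}$ and $B_k=A^{-1/2}(\partial_kA)A^{-1/2}$, and sum over repeated indices. We differentiate $\log\det A=\log(\kappa\tilde\rho)$ twice and use $\partial_k\partial_lA_{\mu\nu}=\partial_\mu\partial_\nu A_{kl}$. This gives
\begin{equation*}
\partial_k\partial_l\log\tilde\rho=A^{\mu\nu}\partial_\mu\partial_\nu A_{kl}-\tr(B_kB_l).
\end{equation*}
The matrix $\kappa\tilde\rho A^{-1}$ is the cofactor matrix of a Hessian, so it is divergence free. An integration by parts yields
\begin{equation*}
\int\limits_{\T_L}A:\mathcal T_2=\int\limits_{\T_L}\tilde\rho\,A^{\mu\nu}\partial_\mu A_{kl}\,\partial_\nu A_{kl}+\int\limits_{\T_L}\tilde\rho\,A_{kl}\tr(B_kB_l)\geq0.
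\end{equation*}
For the last term, note that $(A_{kl})$ is positive definite and that $(\tr(B_kB_l))$ is a Gram matrix, the $B_k$ being symmetric.

We combine this with \eqref{e.tensor}--\eqref{e.lower}. On a fundamental domain centered at the origin, $\tilde\rho\geq\chi\rho$ and $\tilde\Pi\geq\chi\Pi$. Letting $L\rightarrow\infty$ and then $\chi\uparrow1$ proves \eqref{e.mor2}.
\end{proof}

\noindent{\bf Step 2: trapping of the high frequency mass.} We return to the solution $u$ of Theorem \ref{theo.crit}.

\begin{proposition}\label{prop.trap}
There exists $c_0=c_0(\Lambda)\in(0,1)$ with the following property. Let $J$ be a compact subinterval of the interval of existence, with $a^4|J|\leq1$, and let $t_*$ be one of its endpoints. For $N>0$, set
\begin{equation*}
v(t):=e^{i(t-t_*)\Delta}P_{\leq N}u(t_*),\qquad w:=u-v.
\end{equation*}
Assume that, for some $m>0$ and $\beta_1,\beta_2\geq0$,
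\begin{gather}
\|w(t_*)\|_2^2\leq m\leq EN^{-2},\label{e.T1}\\
\|v(t)\|_\infty\leq\beta_1+\beta_2\min\big(N,|t-t_*|^{-\frac12}\big)\quad\mbox{on } J,\label{e.T2}\\
\big(\beta_1|J|^\frac16+\beta_2N^\frac23\big)m^\frac1{12}E^\frac5{12}\leq c_0,\label{e.T3}\\
\int_J\|v(t)\|_{10}^5\,dt\leq c_0m^\frac12.\label{e.T4}
\end{gather}
Then
\begin{equation}\label{e.trap}
\sup_{t\in J}\|w(t)\|_2^2\leq2m\qquad\mbox{and}\qquad\int\limits_J\int\limits_{\R^3}|w|^5\,dxdt\lesssim|J|^\frac16m^\frac{13}{12}E^\frac5{12}.
\end{equation}
\end{proposition}

We will use this proposition backward in time in (Step 3) and forward in time in (Step 4). No spacetime norm of $u$ is assumed to be bounded, and $w$ may carry all the energy.

\begin{proof}[Proof of Proposition \ref{prop.trap}]
Since $i\partial_tw+\Delta w=F(u)$, the quantities $\rho,j,S$ associated to $w$ satisfy
\begin{align*}
\partial_t\rho+\nabla\cdot j&=\sigma:=2\im(\bar wF(u)),\\
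\partial_tj+\nabla\cdot(S-D^2\rho)&=2\re\big(\overline{F(u)}\nabla w-\bar w\nabla F(u)\big)\\
&=-\nabla\Pi_0-4\re\big(\overline{(F(u)-F(v))}\,\nabla v\big),
\end{align*}
where
\begin{equation*}
\Pi_0:=2\re(\bar wF(u))-2V(|u|^2)+2V(|v|^2).
\end{equation*}
Here we used $\nabla V(|u|^2)=2\re(\overline{F(u)}\nabla u)$, and the same identity for $v$.

We have $\im(\bar wF(w))=0$ and $\re(\bar wF(w))=\rho V'(\rho)$. Hence \eqref{e.F1} gives
\begin{equation}\label{e.sigma}
|\sigma|+\big|\Pi_0-2(\rho V'(\rho)-V(\rho))\big|\lesssim|v||w|^5+|v|^5|w|.
\end{equation}
By \eqref{e.F1} and \eqref{e.F2}, $\rho V'(\rho)-V(\rho)\geq\Lambda^{-1}\rho^3-Ca^4\rho$ for all $\rho\geq0$. Young's inequality then provides $C_1=C_1(\Lambda)$ such that
\begin{equation*}
\Pi:=\Pi_0+C_1\big(a^4|w|^2+|v|^5|w|\big)\geq\Lambda^{-1}|w|^6.
\end{equation*}
With this $\Pi$, the system \eqref{e.system} holds, and
\begin{equation}\label{e.b}
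|b|\lesssim|\nabla v||w|^5+|v|^4|\nabla v||w|+|v|^5|\nabla w|+a^4|w||\nabla w|.
\end{equation}

We now run a continuity argument. Let $J'\subset J$ be a compact interval with endpoint $t_*$ on which
\begin{equation}\label{e.boot}
\sup_{J'}\|w\|_2^2\leq2m\qquad\mbox{and}\qquad X:=\int_{J'}\|v\|_\infty\|w\|_5^5\,dt\leq m.
\end{equation}
Put $p=(mE)^{1/2}$, so that $Nm\leq p$ by \eqref{e.T1}. We have $\|\nabla w\|_2\leq2E^{1/2}$, hence $\|j\|_1\lesssim p$ on $J'$. Bernstein's inequality gives $\|\nabla v\|_q\lesssim N\|v\|_q$. Thus \eqref{e.sigma}, \eqref{e.b} and \eqref{e.T4} imply
\begin{align*}
\|\sigma\|_{L^1(J'\times\R^3)}&\lesssim X+c_0m\lesssim m,\\
\|b\|_{L^1(J'\times\R^3)}&\lesssim NX+c_0Nm+c_0p+a^4|J|p\lesssim p.
\end{align*}
For every interval $I\subset J'$, H\"older's inequality and Proposition \ref{prop.mor} give
\begin{align}
\begin{split}\label{e.L5}
\int\limits_I\int\limits_{\R^3}|w|^5&\leq\Big(\int\limits_I\int\limits_{\R^3}|w|^4\Big)^\frac13\Big(\int\limits_I\int\limits_{\R^3}|w|^\frac{11}2\Big)^\frac23\\
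&\lesssim(mp)^\frac13\big(|I|^\frac14m^\frac12p^\frac34\big)^\frac23=|I|^\frac16m^\frac{13}{12}E^\frac5{12}.
\end{split}
\end{align}
We apply this with $I=J'$, and with $I=J'\cap\{|t-t_*|\leq2^kN^{-2}\}$ for $k\geq0$. By \eqref{e.T2} and \eqref{e.T3},
\begin{equation*}
X\lesssim\Big(\beta_1|J|^\frac16+\beta_2\sum_{k\geq0}2^{-\frac k2}N(2^kN^{-2})^\frac16\Big)m^\frac{13}{12}E^\frac5{12}\lesssim c_0m.
\end{equation*}
In turn, $\|w\|_2^2\leq m+\|\sigma\|_{L^1(J'\times\R^3)}\leq(1+Cc_0)m$ on $J'$. For $c_0$ small, both inequalities in \eqref{e.boot} are strictly improved. Hence they hold with $J'=J$, and \eqref{e.L5} gives \eqref{e.trap}.
\end{proof}

\noindent{\bf Step 3: a frequency gap and the waves coming from the past.} We first record a dispersive estimate for the nonlinearity. For any time $s$ and any $\tau,H,N>0$,
\begin{align}
\begin{split}\label{e.disp}
\|e^{i\tau\Delta}P_{\leq N}F(u(s))\|_\infty\lesssim\ &\min(N^3,\tau^{-\frac32})\int\limits_{\{|u(s)|>H\}}|u(s)|^5\,dx\\
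&+\tau^{-\frac34}H^\frac74\big(EZ_H(s)\big)^\frac38,
\end{split}
\end{align}
where
\begin{equation*}
Z_H(s):=\int\limits_{\R^3}\min(|u(s)|,H)^\frac{20}3dx.
\end{equation*}
The same holds without $P_{\leq N}$ if we set $N=\infty$.

To prove it, write $F(u)=F_1+F_2$ with $F_1=\zeta(|u|/H)F(u)$, where $\zeta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The $L^1$--$L^\infty$ estimate applied to $F_2$ gives the first term. Next, \eqref{e.F1} implies
\begin{equation*}
|F_1|\lesssim\min(|u|,H)^5,\qquad|\nabla F_1|\lesssim\min(|u|,H)^4|\nabla u|.
\end{equation*}
Hence $\|F_1\|_{4/3}\lesssim Z_H^{3/4}$ and $\|\nabla F_1\|_{4/3}\lesssim H^{7/3}Z_H^{1/4}E^{1/2}$. The second term now follows from the $L^{4/3}$--$L^4$ dispersive estimate and the inequality $\|f\|_\infty\lesssim\|f\|_4^{1/4}\|\nabla f\|_4^{3/4}$.

By Sobolev's inequality, $\|u\|_6^6\lesssim E^3$ and $Z_H\lesssim H^{2/3}E^3$. Taking $H=\tau^{-1/4}$ in \eqref{e.disp}, we obtain
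\begin{equation}\label{e.far}
\|e^{i\tau\Delta}F(u(s))\|_\infty\lesssim E^3\tau^{-\frac54}.
\end{equation}
Taking instead $H=\|u(s)\|_\infty$ and using Duhamel's formula, we obtain
\begin{equation*}
\|u(t)\|_\infty\leq\|e^{it\Delta}u(0)\|_\infty+CE^\frac32t^\frac14\|u\|^2_{L^\infty([0,t]\times\R^3)}.
\end{equation*}
If $a^4T\leq E^{-7}$, this inequality, \eqref{e.hyplin} and a continuity argument give $\|u(T)\|_\infty\leq2a$. We therefore assume from now on that $a^4T\geq E^{-7}$.

We fix the parameters
\begin{equation*}
\ep:=E^{-\frac9{10}},\qquad\mu:=E^{-\frac32},\qquad h:=E^{-\frac3{10}},\qquad\phi:=E^{-\frac65}.
\end{equation*}
They satisfy
\begin{equation}\label{e.relations}
h\mu^\frac1{12}E^\frac5{12}=E^{-\frac1{120}},\qquad\mu^\frac{13}{12}E^\frac5{12}=E^{-\frac1{120}}\phi,\qquad\phi E^\frac56\leq h.
\end{equation}

Let us select the gap. Rescale so that $a=E^{-6}$. With the unitary Fourier transform, define
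\begin{equation*}
e(N):=\int\limits_{\R^3}\min\Big(\frac{|\xi|}N,\frac N{|\xi|}\Big)^\frac1{10}|\xi|^2|\hat u(T,\xi)|^2\,d\xi.
\end{equation*}
Then $\int_0^\infty e(N)\frac{dN}N\lesssim E$, and $e(N)\leq2e(N')$ whenever $\frac12\leq N/N'\leq2$. Let $c_1>0$ be a small absolute constant. By the pigeonhole principle, there is an integer $1\leq k\lesssim E/(c_1\ep)$ such that $e\leq c_1\ep$ on $[E^{8(k-1)},E^{8k}]$.

We rescale once more, with $\lambda=E^{3/10-8k}\leq1$. This gives
\begin{equation}\label{e.gap}
a\leq E^{-6},\qquad T\geq E^{17},\qquad e(N)\leq c_1\ep\quad\mbox{for}\ E^{\frac3{10}-8}\leq N\leq E^\frac3{10}.
\end{equation}
We also translate time, so that $u$ is defined on $[-T,0]$. In these variables $a^{-1}=E^6\lambda^{-1/2}\leq\exp(CE^{19/10}\log E)$. Hence Theorem \ref{theo.crit} will follow from
\begin{equation}\label{e.goal}
\|u(0)\|_\infty\leq h.
\end{equation}

Let $1\leq\ell\leq E^{16}$, and put
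\begin{equation*}
N=E^\frac3{10}\ell^{-\frac12},\qquad v^\ell(t)=e^{it\Delta}P_{\leq N}u(0),\qquad w^\ell=u-v^\ell.
\end{equation*}
The definition of $e$ gives $\|w^\ell(0)\|_2^2\leq N^{-2}e(N)$ and $\|v^\ell(t)\|^2_{\dot H^{21/20}}\lesssim N^{1/10}e(N)$. We use \eqref{e.gap}, the embedding $\dot H^{21/20}\subset L^{20/3}$ and Bernstein's inequality. For $c_1$ small enough, we get $\|w^\ell(0)\|_2^2\leq\ep N^{-2}=\mu\ell$, and $\|v^\ell(t)\|_q\leq\ep^{1/2}N^{1/2-3/q}$ for $\frac{20}3\leq q\leq\infty$. With $H_\ell:=2h\ell^{-1/4}$, this yields for all $t$
\begin{equation}\label{e.vell}
\|v^\ell\|_\infty\leq\tfrac12H_\ell,\qquad\|v^\ell\|_{10}^5\leq E^{-\frac65}\mu^\frac12\ell^{-\frac12},\qquad\|v^\ell\|_{20/3}^{20/3}\leq\ep^3H_\ell^\frac23.
\end{equation}

We apply Proposition \ref{prop.trap} with $J=[-\ell,0]$, $t_*=0$, $m=\mu\ell$, $\beta_1=h\ell^{-1/4}$ and $\beta_2=0$. The left hand side of \eqref{e.T3} equals $E^{-1/120}$ by \eqref{e.relations}. The other hypotheses follow from \eqref{e.gap} and the bounds just obtained. Therefore
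\begin{equation}\label{e.well}
\sup_{[-\ell,0]}\|w^\ell\|_2^2\leq2\mu\ell,\qquad\int_{-\ell}^0\|w^\ell\|_5^5\,dt\lesssim E^{-\frac1{120}}\phi\,\ell^\frac54.
\end{equation}
Define
\begin{equation*}
f_\ell(s):=\int\limits_{\{|u(s)|>H_\ell\}}|u(s)|^5\,dx.
\end{equation*}
On the domain of integration we have $|u|\leq2|w^\ell|$. Hence
\begin{equation}\label{e.fell}
\int_{-\ell}^0f_\ell(s)\,ds\lesssim E^{-\frac1{120}}\phi\,\ell^\frac54.
\end{equation}
Moreover, for $s\in[-\ell,0]$,
\begin{equation*}
Z_{H_\ell}(s)\lesssim\|v^\ell\|_{20/3}^{20/3}+H_\ell^\frac{14}3\|w^\ell\|_2^2\lesssim(\ep^3+h^4\mu)H_\ell^\frac23\lesssim E^{-1}H_\ell^\frac23.
\end{equation*}
Thus, for $s\in[-\ell,0]$ and all $\tau,N>0$, estimate \eqref{e.disp} becomes
\begin{equation}\label{e.disp2}
\|e^{i\tau\Delta}P_{\leq N}F(u(s))\|_\infty\lesssim\min(N^3,\tau^{-\frac32})f_\ell(s)+\tau^{-\frac34}h^2\ell^{-\frac12}.
\end{equation}

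Now let $-\frac12\leq t_*\leq t\leq0$, and let $N>0$ be arbitrary. We apply $P_{\leq N}$ to Duhamel's formula
\begin{equation*}
e^{i(t-t_*)\Delta}u(t_*)=e^{i(t+T)\Delta}u(-T)-i\int_{-T}^{t_*}e^{i(t-s)\Delta}F(u(s))\,ds,
\end{equation*}
and estimate each part in $L^\infty(\R^3)$:
\begin{enumerate}[label=(\arabic*)]
\item the first term is $O(a)$, by \eqref{e.hyplin};
\item the times $s\leq-\frac12E^{16}$ contribute $O(E^{-1})$, by \eqref{e.far};
\item for dyadic $\ell\in[2,E^{16}]$ and $s\in[-\ell,-\frac\ell2]$, we have $t-s\geq\frac\ell4$, so these times contribute $O((\phi+h^2)\ell^{-1/4})$ by \eqref{e.fell} and \eqref{e.disp2};
\item for $s\in[-1,t_*]$, we use \eqref{e.disp2} with $\ell=1$, and its second term contributes $O(h^2)$.
\end{enumerate}
Each of $a$, $E^{-1}$ and $\phi$ is at most $h^2$. Writing $f:=f_1$, we conclude that
\begin{equation}\label{e.key}
\|e^{i(t-t_*)\Delta}P_{\leq N}u(t_*)\|_\infty\lesssim h^2+\int_{-1}^{t_*}\min\big(N^3,(t-s)^{-\frac32}\big)f(s)\,ds.
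\end{equation}

\noindent{\bf Step 4: transfer of the smallness to arbitrarily small scales.} Recall that $f(s)$ is the integral of $|u(s)|^5$ over $\{|u(s)|>2h\}$. We claim that
\begin{equation}\label{e.claim}
\int_{-\ell}^0f(s)\,ds\leq\phi\,\ell^\frac73\qquad\mbox{for all dyadic}\ \ell\leq1.
\end{equation}
For $\ell\geq\frac14$, this follows from \eqref{e.fell} with $\ell=1$, since $E$ is large. Let $\ell\leq\frac18$ be dyadic, and assume \eqref{e.claim} for all larger dyadic values up to $1$.

By the weak type $(1,1)$ inequality, there is a time $t_*\in[-4\ell,-2\ell]$ at which the Hardy-Littlewood maximal function of $f\mathbf 1_{[-8\ell,0]}$ is $O(\phi\ell^{4/3})$. We set
\begin{equation*}
J=[t_*,0],\qquad m=\mu\ell^2,\qquad N=(E/m)^\frac12=E^\frac54\ell^{-1},
\end{equation*}
and define $v$ and $w$ as in Proposition \ref{prop.trap}. Let us check its four hypotheses.

First, \eqref{e.T1} holds because $\|P_{>N}u(t_*)\|_2^2\leq EN^{-2}=m$.

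Second, we estimate the integral in \eqref{e.key} for $t\in J$. For dyadic $\ell'\in[16\ell,1]$ and $s\in[-\ell',-\frac{\ell'}2]$, we have $t-s\geq\frac{\ell'}4$. By the induction hypothesis, the times $s\leq-8\ell$ contribute at most $C\phi\sum_{\ell'}(\ell')^{5/6}\lesssim\phi$. On $[-8\ell,t_*]$, the kernel is a nonincreasing function of $t_*-s$, and its integral is $O(\min(N,(t-t_*)^{-1/2}))$. This part is therefore controlled by the maximal function at $t_*$. Since $C(h^2+\phi)\leq\frac h2$, we obtain \eqref{e.T2} with
\begin{equation}\label{e.betas}
\beta_1=\frac h2,\qquad\beta_2=C\phi\,\ell^\frac43.
\end{equation}

Third, $\beta_2N^{2/3}\lesssim\phi E^{5/6}\leq h$ by \eqref{e.relations}, and $m\leq\mu$. The left hand side of \eqref{e.T3} is therefore $O(E^{-1/120})$.

Fourth, we compare $v$ with the free wave $v^1$ of (Step 3). Since $P_{\leq N}v^1=v^1$, we have
\begin{equation*}
z(t):=v(t)-v^1(t)=e^{i(t-t_*)\Delta}P_{\leq N}w^1(t_*).
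\end{equation*}
Hence $\|z\|_2^2\leq2\mu$ by \eqref{e.well}. By \eqref{e.vell} and \eqref{e.betas},
\begin{equation*}
\int_J\|z\|_\infty^4\,dt\lesssim h^4\ell+\beta_2^4N^2\lesssim E^{-\frac65}\ell+E^{-\frac{23}{10}}\ell^\frac{10}3\lesssim E^{-\frac65}\ell.
\end{equation*}
Using $\|z\|_{10}^5\leq\|z\|_\infty^4\|z\|_2$ and \eqref{e.vell} again, we get
\begin{equation*}
\int_J\|v\|_{10}^5\,dt\lesssim E^{-\frac65}\mu^\frac12\ell=E^{-\frac65}m^\frac12,
\end{equation*}
which gives \eqref{e.T4}.

Proposition \ref{prop.trap} and \eqref{e.relations} now yield
\begin{equation*}
\|w(0)\|_2^2\leq2\mu\ell^2,\qquad\int_J\|w\|_5^5\,dt\lesssim\ell^\frac16(\mu\ell^2)^\frac{13}{12}E^\frac5{12}=E^{-\frac1{120}}\phi\,\ell^\frac73.
\end{equation*}
For $t\in[-\ell,0]$ we have $t-t_*\geq\ell$, so $\|v(t)\|_\infty\leq\frac h2+C\phi\leq h$. Consequently $f\leq32\|w\|_5^5$ on $[-\ell,0]$. None of the constants above depends on $\ell$, and the factor $E^{-1/120}$ absorbs them. This closes the induction and proves \eqref{e.claim}.

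Along the way we have written $u(0)=v(0)+w(0)$, with $\|v(0)\|_\infty\leq h$ and $\|w(0)\|_2^2\leq2\mu\ell^2$, for arbitrarily small $\ell$. Hence \eqref{e.goal} holds, and Theorem \ref{theo.crit} is proved.\qed

\begin{remark}\label{rem.indep}
The argument above does not use the large data theory of \cite{Bou99,CKSTT08}. For $F(z)=|z|^4z$, it gives in particular another proof of global regularity for the quintic equation with data in $\HH$.
\end{remark}

\section{Regularity and scattering for the logarithmically supercritical equation}
\label{sec.log}

We now prove Theorem \ref{theo.log}. By time reversal, it is enough to consider positive times. Implicit constants may depend on $\alpha$.

\noindent{\bf Step 1: estimating the critical quantity and applying Theorem \ref{theo.crit}.} Let $u\in C([0,T];\HH)$ solve \eqref{e.nls}, and set
\begin{equation*}
M:=\|u\|_{L^\infty([0,T]\times\R^3)},\qquad M_0:=2+\sup_{t\in\R}\|e^{it\Delta}u_0\|_\infty\lesssim1+\|u_0\|_\HH.
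\end{equation*}
We bound $M$ independently of $T$. We may assume that $M\geq M_0^2$.

Fix a smooth nondecreasing function $\eta:[0,\infty)\rightarrow[0,2]$, with $\eta(s)=s$ on $[0,1]$ and $\eta$ constant on $[2,\infty)$. Define
\begin{equation*}
g_M(\rho):=g\big(M^2\eta(\rho/M^2)\big),\qquad G:=g(2M^2)\lesssim(\log M)^\alpha.
\end{equation*}
The function $g_M$ is nondecreasing and equals $g$ on $[0,M^2]$. It satisfies $g_M(\rho)+\rho g_M'(\rho)\lesssim G$ for all $\rho$, and $g_M(\rho)\geq g(M)\gtrsim G$ for $\rho\geq M$.

The function $U:=G^{1/4}u$ solves $i\partial_tU+\Delta U=V'(|U|^2)U$, where
\begin{equation*}
V'(\rho)=G^{-1}\rho^2g_M(G^{-\frac12}\rho),\qquad V(0)=0.
\end{equation*}
Since $V'(\rho)/\rho^2$ is nondecreasing, $\rho V'(\rho)-V(\rho)\geq\frac23\rho V'(\rho)$. The nonlinearity is therefore $(\Lambda,a)$-quintic with $a:=G^{1/4}M^{1/2}$, and with $\Lambda$ independent of $M$. Hypothesis \eqref{e.hyplin} holds at all times because $M_0\leq M^{1/2}$. By conservation of energy,
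\begin{equation}\label{e.interp}
\|\nabla U(t)\|_2^2\leq E:=2+G^\frac12\mathcal E(u_0)\lesssim(2+\mathcal E(u_0))(\log M)^\frac\alpha2.
\end{equation}
This inequality plays the role of the interpolation inequality in \cite{BP21}.

Applying Theorem \ref{theo.crit} on $[0,t]$ for every $t\leq T$, we find
\begin{equation}\label{e.loop}
M\leq M^\frac12\exp\big(CE^\frac{19}{10}\log E\big).
\end{equation}
Since $\alpha<\frac{20}{19}$, we can choose $\gamma>\frac{19}{10}$ with $\alpha\gamma<2$. By \eqref{e.interp} and \eqref{e.loop},
\begin{equation*}
(\log M)^{1-\frac{\alpha\gamma}2}\lesssim(2+\mathcal E(u_0))^\gamma.
\end{equation*}
This proves \eqref{e.logbound} on every interval of existence. By the local theory, $u$ is global and retains the $H^k$ regularity of its data.

\noindent{\bf Step 2: decay of the amplitude and scattering.} From now on, constants may depend on $u_0$, and $M\geq4$ denotes a bound for $|u|$ on $\R\times\R^3$. The solution $u$ also solves the equation with nonlinearity $F(z)=g_M(|z|^2)|z|^4z$. Since $g(0)>0$, there is a $\Lambda=\Lambda(M)$ such that $F$ is $(\Lambda,a)$-quintic for every $a>0$.

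By the dispersive estimate and density, $\|e^{it\Delta}u_0\|_\infty\rightarrow0$. For each $a>0$, Theorem \ref{theo.crit} thus gives $\|u(T)\|_\infty\lesssim a$ for all large $T$. In other words,
\begin{equation}\label{e.decay}
\|u(t)\|_\infty\rightarrow0\qquad\mbox{as}\quad t\rightarrow\infty.
\end{equation}
For $k=1,2$, the H\"older and Gagliardo-Nirenberg inequalities give, on any time interval,
\begin{equation}\label{e.nonlin}
\|\nabla^kF(u)\|_{L^2_tL^{6/5}_x}\lesssim\|u\|^4_{L^{10}_{t,x}}\|\nabla^ku\|_{L^{10}_tL^{30/13}_x}.
\end{equation}
We slice an interval $I$ into pieces on which the $L^{10}_{t,x}$ norm is small, and apply the Strichartz estimates on each piece. This shows that $\|\nabla u\|_{L^{10}(I;L^{30/13})}$ is bounded in terms of the energy and of $\|u\|_{L^{10}(I\times\R^3)}$. The same holds for $\nabla^2u$, with a bound that also depends on the $\dot H^2$ norm of $u$ at the left endpoint of $I$.

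To bound the $L^{10}_{t,x}$ norm, we use two results on the equation
\begin{equation*}
i\partial_t\tilde u+\Delta\tilde u=g(0)|\tilde u|^4\tilde u,\qquad\tilde u(t_1)=u(t_1).
\end{equation*}
By \cite[Theorem 1.1]{CKSTT08}, $\tilde u$ is global and $\|\tilde u\|_{L^{10}(\R\times\R^3)}\leq K$, where $K$ depends only on a bound for $\|\nabla u(t_1)\|_2$. In particular, $K$ is independent of $t_1$. The second result is the stability lemma \cite[Lemma 3.10]{CKSTT08}. Let $I=[t_1,t_2]$, and suppose that $\|u\|_{L^{10}(I\times\R^3)}\leq K+2$. If $u$ solves this equation up to an error $R$, and $\|\nabla R\|_{L^2(I;L^{6/5})}$ is small enough in terms of $K$ and the energy, then $\|u-\tilde u\|_{L^{10}(I\times\R^3)}\leq1$.

In our case $R=(g(|u|^2)-g(0))|u|^4u$, so $|\nabla R|\lesssim|u|^6|\nabla u|$. Whenever $\|u\|_{L^{10}(I\times\R^3)}\leq K+2$, we therefore have
\begin{equation*}
\|\nabla R\|_{L^2(I;L^{6/5})}\leq C(K)\sup_{t\geq t_1}\|u(t)\|_\infty^2.
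\end{equation*}
By \eqref{e.decay}, this is as small as required once $t_1$ is large. The stability lemma then improves the bound $K+2$ to $K+1$. By continuity in $t_2$, we obtain $u\in L^{10}([0,\infty)\times\R^3)$.

It now follows from \eqref{e.nonlin} that $\nabla^kF(u)\in L^2(0,\infty;L^{6/5})$ for $k=1,2$. By the Strichartz estimates, $e^{-it\Delta}u(t)$ converges in $\HH$ as $t\rightarrow\infty$. Theorem \ref{theo.log} is proved.\qed

\begin{remark}\label{rem.general}
We only used that $g$ is smooth, positive and nondecreasing, and that
\begin{equation*}
\rho g'(\rho)\lesssim g(\rho),\qquad g(2\rho^2)\lesssim g(\rho),\qquad g(\rho)\lesssim\log^\alpha(2+\rho)
\end{equation*}
for some $\alpha<\frac{20}{19}$. Theorem \ref{theo.log} holds for every such $g$, with constants depending on $g$. In particular, it covers the three-dimensional equation of \cite{Roy11} for every exponent $c>0$ and all data in $\HH$, radial or not.
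\end{remark}

\section{Final discussion: the case of faster growth}

It is natural to ask how far the argument of Section \ref{sec.log} can be pushed. The exponent $\frac{19}{10}$ was chosen for convenience. If \eqref{e.crit} held with an exponent $\beta$ in its place, the same proof would give Theorem \ref{theo.log} for $\alpha<2/\beta$. We do not know whether global regularity holds for all $\alpha$.

Supercritical powers are out of reach of this scheme. For $g(\rho)$ of size $\rho^\delta$, the critical quantity in \eqref{e.interp} has size $M^\delta\mathcal E(u_0)$. Inequality \eqref{e.loop} is then satisfied by all large $M$, and gives no bound for general data. Some restriction on the growth of $g$ is in any case necessary. Smooth solutions of the defocusing equation can blow up for certain supercritical powers; see \cite{MRRS22} in higher dimensions and the recent preprint \cite{BCGS26} in dimension three.

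\end{document}
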